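\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\CC}{\widehat{\mathbb C}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\wa}{\mathsf a}
\newcommand{\wb}{\bar{\mathsf a}}
\newcommand{\hole}[1]{\langle #1\rangle}

\title{A topological mating of quadratic polynomials which is not rational}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We construct non-renormalizable quadratic polynomials $P$ and $Q$, with locally connected Julia sets, whose topological mating is a branched covering of the sphere but is not conjugate to any rational map. The quadratic mating conjecture therefore fails even among topologically mateable pairs. The obstruction is analytic. It is a Douady--Hubbard cascade of satellite cycles which is shared between $P$ and $Q$ and is present in neither of them.
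\end{abstract}
\maketitle

\section{Introduction}
Tuning and mating are the two classical ways of building a holomorphic dynamical system from a pair of polynomials. In each case one first glues Julia sets together to obtain a topological model, and then looks for a holomorphic map with the same dynamics. For postcritically finite polynomials the second step is governed by Thurston's theorem. The harder question is what happens when the critical orbits are infinite.

For primitive tuning there is no obstruction. This is due to Douady and Hubbard \cite{DH} in degree two. In higher degree, Shen and Wang \cite{SW} confirmed a conjecture of Inou and Kiwi \cite{IK}: in the primitive case, a hyperbolic center can be tuned with every generalized polynomial whose Julia set is fiberwise connected. See \cite{Wa} for a non-hyperbolic version.

Mating \cite{Do} may be viewed as tuning both superattracting basins of $z^2$ at once. Two quadratic polynomials with locally connected Julia sets are {\em topologically mateable} if gluing their filled Julia sets along opposite external angles produces a sphere. They are {\em conformally mateable} if moreover the induced map is conjugate to a rational map, conformally on the interiors of the filled Julia sets. Rees, Tan and Shishikura \cite{Re,Ta,Sh} proved that postcritically finite pairs are conformally mateable unless they lie in conjugate limbs of the Mandelbrot set. The {\em quadratic mating conjecture} extends this to all pairs with locally connected Julia sets; see \cite[Conjecture 2.4]{Ju} and \cite{Bu}. It holds for geometrically finite pairs \cite{HT}, for certain Siegel and parabolic polynomials \cite{YZ,FY}, and for large classes of matings with the basilica \cite{AY,Du}. Epstein showed that mating is discontinuous (see \cite{Bu}). Jung \cite{Ju} and Sodr\'e \cite{Sod} produced many topological matings with infinite critical orbits, without constructing rational maps. In degree three, Shishikura and Tan \cite{ST} found a topological mating which is not rational because of a Thurston obstruction. We know of no earlier example in degree two.

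In this paper we show that the passage from the topological model to a rational map can fail in degree two.

\begin{maintheorem}
There are uncountably many pairs $(P,Q)$ of non-renormalizable quadratic polynomials in the $1/5$-limb of the Mandelbrot set, whose Julia sets are dendrites, such that:
\begin{enumerate}
\item all ray classes are trees of uniformly bounded diameter, so that the topological mating is a branched covering of the sphere;
\item this branched covering is not topologically conjugate to a rational map.
\end{enumerate}
\end{maintheorem}

The $1/5$-limb is not conjugate to itself. So the conjecture is false, and it remains false if one assumes topological mateability or replaces ray equivalence by its closure. Our pairs are limits of postcritically finite pairs in the same limb, all of which are conformally mateable.

The obstruction comes from the Douady--Hubbard construction of non-locally connected Julia sets \cite{Mi1,So}. There a cascade of satellite cycles, with rotation numbers $1/N_k$ tending rapidly to zero, stays away from the critical point. We build such a cascade in the mating, but take its cycles alternately from $P$ and from $Q$. Both polynomials are then non-renormalizable, and in the topological mating the cycles converge to the critical points. A rational realization would have a polynomial-like restriction containing both critical orbits, and for this restriction we show that each cycle is very close to the preceding one. The last step is the delicate one, since with two critical points a nearly parabolic cycle has several cycles with which it could merge. The growth condition on $(N_k)$ comes from compactness and is not effective.

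We define the polynomials in \S\ref{sec:model}, using a self-similar symbolic model, and construct their topological mating in \S\ref{sec:top}. In \S\ref{sec:pl} we determine the combinatorics of the polynomial-like restriction of a supposed rational realization. Its parabolic limits are studied in \S\ref{sec:par}, and \S\ref{sec:proof} concludes the proof.

\section{A symbolic model}\label{sec:model}
Throughout, $\{X,Y\}=\{P,Q\}$. Angles in $\R/\Z$ are written as binary sequences, $\sigma$ is the shift, and $\sigma^nt$ is the {\em tail} of $t$ at position $n$. Sequences are ordered lexicographically, and $[s,t]$ is the closed interval with endpoints $s,t$ in either order.

\subsection{Matings}
Let $P,Q$ be quadratic polynomials whose Julia sets are dendrites. The formal mating $F:S^2\to S^2$ is obtained by gluing their planes along the circles at infinity, the angle $t$ for $Q$ to the angle $-t$ for $P$. The two closed external rays form an arc, the {\em ray} $t$, and we use the label $t$ for both halves. These rays cover $S^2$. We write $t\sim_Xt'$ if $t\ne t'$ and the two rays have the same endpoint in the Julia set $K(X)$. A {\em ray class} is a maximal union of rays joined by finite chains. It is a graph whose edges are rays. By a criterion of Epstein, if all ray classes are trees of uniformly bounded diameter, then collapsing them yields a sphere on which $F$ induces a branched covering, the {\em topological mating} (\cite{PM}, \cite[Proposition 2.5]{Ju}).

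Suppose that the ray $\theta_X$ lands at the critical value of $X$. For distinct non-dyadic angles $t,t'$, consider the condition
\begin{equation}\label{eq:rule}
t_n\neq t_n'\iff \theta_X\in[\sigma^nt,\sigma^nt'].
\end{equation}
It expresses that the $(n-1)$-th iterates lie on the same side of the diameter joining the two preimages of $\theta_X$. As is well known, if (\ref{eq:rule}) holds for all $n\ge1$, then $t\sim_Xt'$. Conversely, $t\sim_Xt'$ implies (\ref{eq:rule}) for each $n$ such that the ray $\sigma^nt$ does not land at the critical value.

\subsection{Pairs}
Consider binary sequences whose positions have the types $P$ and $Q$ alternately. Let $\Sigma_X$ consist of those which start with an $X$-bit, and let $\Sigma=\Sigma_P\sqcup\Sigma_Q$. Suppose we are given non-periodic {\em reference sequences} $\Theta_P\in\Sigma_Q$ and $\Theta_Q\in\Sigma_P$. Distinct sequences $u,v$ which start with the same type form an {\em $X$-pair} if they have the same $Y$-bits and, at every $X$-position $n$,
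$$u_n\ne v_n\iff\Theta_X\in[\sigma^nu,\sigma^nv].$$
A position where they differ is a {\em flip}. The word common to $u$ and $v$ between two consecutive flips is a prefix of $\Theta_X$. Every pair is the shift of exactly two pairs, and $(0\Theta_X,1\Theta_X)$ is an $X$-pair.

A compact subset of $\Sigma_X$ is {\em linked} if every locally constant function on it, which takes equal values on the two members of each pair in the set, is constant. Its shift is then linked. Its image under a continuous map that identifies pairs is connected.

\begin{Lemma}\label{lem:linked}
$\Sigma_P$ and $\Sigma_Q$ are linked. If $\cZ\subset\Sigma_Y$ is linked and contains $\Theta_X$, then $\sigma^{-1}\cZ$ is linked.
\end{Lemma}
\begin{proof}
If $\phi$ is a function as in the definition, so is $u\mapsto\{\phi(0u),\phi(1u)\}$. The latter depends on one bit fewer, and its value at $\Theta_X$ is a singleton. This proves the second assertion, and by induction on the number of bits also the first.
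\end{proof}

\subsection{Lifts}
Fix $N\ge6$ and a type $X$, called the {\em central} type. A {\em lift} of $u=x_1y_1x_2y_2\cdots\in\Sigma_X$ is a sequence $B_1B_2\cdots\in\Sigma_X$ of blocks of length $2N$,
\begin{equation}\label{eq:block}
B_i=00\;\,x_i\,(x_iz_i)\;\,\bar x_i\,z_i\;\,(0z_i)^{N-4}\;\,0y_i,\qquad z_i=\max(y_i,\,x_{i+1}z_{i+1}).
\end{equation}
Here $\bar x=1-x$, and $x_iz_i$ is a product. We call an $X$-bit equal to $1$ a {\em marker}, and a maximal string of successive $Y$-bits equal to $1$ a {\em run}. Each block has one marker, which is {\em early} if $x_i=1$ and {\em late} if $x_i=0$.

The lift is unique unless $(x_i,y_i)=(1,0)$ for all large $i$, in which case there are two. Let $\iota(u)$ be the smaller one. On $\Sigma_Y$ put $\iota(y_1x_2y_2\cdots)=\sigma^5\iota(x_1y_1x_2y_2\cdots)$, which does not depend on $x_1$. The map $\iota$ is continuous wherever the lift is unique. Let $\cL_0$ be the compact set of all lifts. The sets $\cL_j=\sigma^j\cL_0$, $j\in\Z/2N$, are the {\em legs}. Put
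$$w=00001\,0^{2N-5},\qquad W=w^\infty=\iota(0^\infty),\qquad W^*=\sigma^4W=(10^{2N-1})^\infty .$$
The following properties are read off from (\ref{eq:block}).
\begin{enumerate}
\item[(L1)] If $u<v$, every lift of $u$ is smaller than every lift of $v$. Likewise $\iota$ is increasing on $\Sigma_Y$.
\item[(L2)] If $u$ begins with $00$, then $\iota(u)$ begins with $0000$. For a nonempty word $s$ we then have $\iota(su)=s'\iota(u)$, where $s'$ is longer than $s$ and does not depend on $u$.
\item[(L3)] In a lift, a tail which begins with a late marker is $\ge W^*$. A tail which begins with an early marker whose block has $z=0$ is $\le W^*$. In particular, $z_i=0$ implies $00B_{i+1}B_{i+2}\cdots\le W$.
\end{enumerate}

Now fix integers $N_k\ge6$, $k\ge1$. At {\em step} $k$ we take $N=N_k$, with central type $P$ for odd $k$ and $Q$ for even $k$, and obtain a map $\iota_k$. Put $q_k=2N_1\cdots N_k$ and $q_0=2$. The reference sequences of {\em level} $k\ge0$ are
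$$\Theta^k_X=\lim_{l\to\infty}\iota_{k+1}\circ\cdots\circ\iota_l(0^\infty),\qquad 0^\infty\in\Sigma_Y .$$
The limits exist by (L2), and $\Theta_X^{k-1}=\iota_k(\Theta_X^k)$.

When step $k$ is under discussion, $X$ denotes its central type and we write $\Theta_X,\Theta_Y$ for $\Theta^{k-1}_X,\Theta_Y^{k-1}$. Since the central types alternate, induction on $l-k$ gives
\begin{equation}\label{eq:theta}
\Theta_X=0^{2N-1}1\,0^{2N-1}11\cdots>\sigma^5W,\qquad \Theta_Y=w^{N_{k+1}-1}\,000011\cdots>W .
\end{equation}
In particular $\Theta_X^k$ begins with $000010$. At step $k+1$ each marker is preceded by $00$, and markers are at least five positions of their type apart. Therefore:
\begin{enumerate}
\item[(L4)] In $\Theta_X$ and $\Theta_Y$, every run begins at a late marker and has length $N-2$, and no two consecutive blocks contain runs.
\end{enumerate}

\begin{Lemma}\label{lem:aper}
In each reference sequence, the bits of either type are not eventually periodic.
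\end{Lemma}
\begin{proof}
If the bits of a given type in $\iota(u)$ eventually have period $n$, so do those in $u$. If the type is central, then the markers have density $1/N$, so $N$ divides $n$ and the bits in $u$ eventually have period $n/N$. This cannot happen infinitely often.
\end{proof}

\begin{Lemma}\label{lem:lift}
The map $\iota_k$ sends pairs of level $k$ to pairs of level $k-1$ of the same type. Two lifts of the same sequence form a $Y$-pair. The legs are linked, and $(W,\sigma^2W)$ is an $X$-pair.
\end{Lemma}
\begin{proof}
By (\ref{eq:block}), (\ref{eq:theta}) and (L3), every lift has the following properties.
\begin{enumerate}
\item[(i)] At a $Y$-position which precedes the marker of its block, the bit is $0$ and the tail exceeds $\Theta_Y$. At the other $Y$-positions of $B_i$, except the last, the bit is $z_i$. The tail there is larger than $\Theta_Y$ if $z_i=1$ and smaller if $z_i=0$.
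\item[(ii)] At an $X$-position other than the fifth bit of a block, the tail exceeds $\Theta_X$, except at an early marker with $z_i=0$, where it is smaller.
\end{enumerate}
At the fifth and the last bit of a block, (L1) translates the condition defining a pair into the same condition at level $k$. Together with (i), this proves the assertions about $Y$-pairs.

Let $(u,v)$ be an $X$-pair of level $k$ with a flip at $x_j$. We claim that $z_j=0$ in both $\iota(u)$ and $\iota(v)$. This is clear if $y_l=0$ for all $l\ge j$. Otherwise take the least $l\ge j$ with $y_l=1$, and the last flip $x_{j'}$ with $j'\le l$. The common word $y_{j'}\cdots x_ly_l$ is a prefix of $\Theta_X^k=00001\cdots$. So $l>j$ and $x_l=0$, which proves the claim. It follows that $\iota(u)$ and $\iota(v)$ have the same $z_i$ and the same $Y$-bits, and (ii) shows that they form an $X$-pair.

The pair $(W,\sigma^2W)$ is the image of $((00)^\infty,(10)^\infty)$. Finally, a function $\phi$ on $\cL_0$ as in the definition of linked sets agrees on the two lifts of a sequence. So $\phi\circ\iota$ is continuous, and it is constant by Lemma \ref{lem:linked}.
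\end{proof}

\subsection{The polynomials}
Put $\wa=0000101010$, $\wb=1111010101$, $\hole0=01$ and $\hole1=10$. Define an increasing map $\tau$ from $\Sigma_P$ and from $\Sigma_Q$ to angles by
$$\tau(u)=\wa\hole{u_1}\wb\hole{u_2}\wa\cdots\quad(u\in\Sigma_P),\qquad
\tau(u)=\wb\hole{u_1}\wa\hole{u_2}\wb\cdots\quad(u\in\Sigma_Q).$$
The two digits encoding an $X$-bit form an {\em $X$-hole}. Let $A_j=\sigma^j\tau(\Sigma_P)$ for $j\in\Z/24$, so that $A_{12}=\tau(\Sigma_Q)$. The interval $I=(1/31,2/31)$ contains $A_0$ and meets no other $A_j$. Hence the $A_j$ are disjoint. Put
$$\theta_X=\tau(\Theta_X^0),\qquad \psi_k=\tau\circ\iota_1\circ\cdots\circ\iota_k .$$
For each $X$, the sets $\psi_k(\Sigma_X)$ are nested, and their diameters tend to zero by (L2). A sequence of period two at level $k$ gives an angle of period $12q_k$.

\begin{Lemma}\label{lem:poly}
The parameter rays of angles $\theta_Q$ and $-\theta_P$ land in the $1/5$-limb, at non-renormalizable polynomials $Q$ and $P$ whose Julia sets are dendrites. The ray $\theta_X$ lands at the critical value of $X$.
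\end{Lemma}
\begin{proof}
Both angles lie in $I$, the wake of this limb. By Yoccoz's theorems \cite{Hu,Mi1,Sch}, it suffices to show that neither is an angle of a small copy of the Mandelbrot set. For a copy of period $n\ge2$, the kneading sequence of such an angle has period $n$ outside the multiples of $n$ (see \cite{Mi2}). At both digits of each $P$-hole of $\theta_Q$ the tail exceeds $\theta_Q$, so the kneading sequence records these digits. One of the two positions is not a multiple of $n$. Hence the $P$-bits of $\Theta^0_Q$ would be periodic, contrary to Lemma \ref{lem:aper}. The other angle is treated symmetrically.
\end{proof}

These are the polynomials of the Main Theorem, for a suitable choice of $(N_k)$.

\begin{Lemma}\label{lem:tau}
The map $\tau$, and hence each $\psi_k$, sends $X$-pairs to angles related by $\sim_X$. If $t\in A_j$ and $t'\sim_Xt$, then $t'\in A_j$, and $t'$ differs from $t$ only in $X$-holes.
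\end{Lemma}
\begin{proof}
By symmetry take $X=Q$. We have $0I<I<1I$. If $s$ is a proper suffix of $\wa\hole\cdot\wb$, possibly empty, then all angles between $s01I$ and $s10I$ exceed $2/31$. So for two angles of $A_0$ which agree outside the $Q$-holes, (\ref{eq:rule}) is automatic except at the last digit of a $Q$-hole. There it is the condition defining a pair. This proves the first assertion.

The rays $1/31$ and $2/31$ land together. Hence all rays landing at the critical value have angles in $I$, and $\sigma^nt'\in I$ whenever $\sigma^nt\in A_0$. Go backwards from such an $n$, using (\ref{eq:rule}) and the same inequalities. We find that $t'$ has $01$ or $10$ in the $Q$-hole, and agrees with $t$ in the preceding $22$ digits.
\end{proof}

\section{The topological mating}\label{sec:top}
The aim of this section is the following result, which holds for every sequence $(N_k)$.

\begin{Theorem}\label{thm:top}
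Every ray class is a tree of diameter at most $20$.
\end{Theorem}

We shall show that a large ray class must enter every level, and that classes which enter every level are small. A sequence $u$ is {\em eventually of period $p$} if $\sigma^{n+p}u=\sigma^nu$ for some $n$. This property is shared by all angles of a ray class.

\subsection{The levels are saturated}
\begin{Lemma}\label{lem:sat}
Consider step $k$. Let $(u,v)$ be a pair of level $k-1$ with $u\in\cL_j$, and suppose that $u$ is not eventually of period $2N$. Then $v\in\cL_j$. If $j=0$ or $j=5$, then $(u,v)$ is the image under $\iota_k$ of a pair.
\end{Lemma}
\begin{proof}
Extending the pair to the left, we may assume that $j=0$. By (L1) it suffices to show that $v$ is a lift.

Suppose that $(u,v)$ is a $Y$-pair. Then $v$ has the same markers as $u$. At a $Y$-position which precedes the marker of its block, both tails exceed $\Theta_Y$, so the bit of $v$ is $0$. At the other $Y$-positions except the last, (i) shows that the bit of $v$ is $1$ if its tail is larger than $\Theta_Y$, and $0$ if it is smaller. Reading a block from right to left, we see that these bits have a common value $z_i$, which satisfies (\ref{eq:block}). The only case needing comment is $y_i=0$, $x_{i+1}=1$, $z_{i+1}=0$. There the relevant tail is at most $w\Theta_Y<\Theta_Y$, so $z_i=0$.

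Suppose that $(u,v)$ is an $X$-pair, and consider the tails at the fifth bit of a block $B_i$ of $u$. If $z_i=1$, both begin with $1$. Then there is no flip at the fifth or at the third bit. If $z_i=0$, the tail of $u$ lies strictly between $\sigma^5W$ and $\sigma^7W$, by (L3). These form an $X$-pair, and rays cannot cross, so the tail of $v$ lies between them too. At the third bit, the tail of either sequence is then smaller than $\Theta_X$ if its fifth bit is $0$, and larger otherwise. So in both cases exactly one of the third and fifth bits of $v$ is $1$. At all other $X$-positions both tails therefore exceed $\Theta_X$, and there is no flip. Thus $v$ arises from $u$ by changing some $x_i$ with $z_i=0$, and it is a lift.
\end{proof}

Suppose that $t'\sim_X\theta_X$. The critical value of $X$ is not periodic, so (\ref{eq:rule}) holds for all $n\ge1$. By Lemmas \ref{lem:tau} and \ref{lem:sat}, $t'\in\psi_k(\Sigma_Y)$ for all $k$. Hence $t'=\theta_X$, which is absurd. So $\theta_X$ is the only ray landing at the critical value, and (\ref{eq:rule}) characterizes $\sim_X$ without exception. The two lemmas now give:
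\begin{enumerate}
\item[(S)] Suppose that a ray class meets $\psi_k(\Sigma_X)$, and that $k=0$ or its angles are not eventually of period $12q_k$. Then all its angles lie in $\psi_k(\Sigma_X)$, and the relations $\sim_P$, $\sim_Q$ among them come from pairs of level $k$.
\end{enumerate}

\subsection{Large classes enter every level}
\begin{Lemma}\label{lem:both}
Suppose that $t\sim_Qt'$ and $t\sim_Pt''$, and that the orbit of $t$ avoids $\theta_P$ and $\theta_Q$. Then some iterate of $t$ lies in $A_0$.
\end{Lemma}
\begin{proof}
The angles $t,t'$ differ at infinitely many positions, again called flips. All words below are taken far to the right. At a flip, one of the two tails is smaller than $\theta_Q$ and so begins with $0000$. We call it the lower tail. By (\ref{eq:rule}),
\begin{enumerate}
\item[($*$)] if the lower tail at a flip is preceded by $0$, then the previous position is also a flip.
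\end{enumerate}
After a flip, $t$ continues with a word $1^i0000$ or $1^i0^j10000$. This is clear if $t$ has the lower tail. Otherwise, either $t$ continues with $0000$, or its next digit $1$ is a flip. If $t'$ has the lower tail at that flip too, the two flips are adjacent by ($*$), and we repeat the argument.

Consequently the first five digits $11110$ of an occurrence of $\wb$ in $t$ are not flips. They end a prefix of $\theta_Q$, so this occurrence is preceded by $\wa\hole\cdot$. Symmetrically, using $t''$, every occurrence of $\wa$ in $t$ is preceded by $\wb\hole\cdot$, and $t$ contains $01111$ infinitely often. It remains to show that $t$ contains $\wa$ infinitely often.

Consider an occurrence of $01111$. If none of its first four digits is a flip, then $0111$ ends a prefix of $\theta_Q$, and $\wa$ occurs shortly before. Otherwise there is a flip among them, at which $t'$ has the lower tail. Going forwards, and backwards by ($*$), we see that all five digits are flips, and that $t'$ reads $10^7$ from the same place. The preceding position is not a flip. So $\theta_Q$ lies between $s01111\cdots$ and $s10^7\cdots$, where $s$ is the common word since the previous flip. As $\theta_Q$ does not contain $0^7$, it begins with $s01111$. Again $\wa$ occurs shortly before.
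\end{proof}

\begin{Lemma}\label{lem:xyx}
Consider step $k$. Let $(u,v)$ be a $Y$-pair of level $k-1$, such that $u$ and $v$ each belong to an $X$-pair. Suppose that all three pairs have infinitely many flips. Then some shift of $u$ is a lift, and $u$ is not eventually of period $2N$.
\end{Lemma}
\begin{proof}
We again work far to the right. After a flip of an $X$-pair, the next $N$ bits of type $Y$ vanish, by (\ref{eq:theta}). If $u$ and $v$ were eventually of period $2N$, all their $Y$-bits would eventually vanish, which is impossible. We also see that every run of $u$ or $v$ lies in a prefix of $\Theta_X$. So it begins at a marker and has length at most $N-2$, by (L4).

The sequences $u$ and $v$ have the same markers. Call the word from one marker up to the next a {\em cell}, and half its length its {\em gap}. Consider a cell of gap $g$ which contains flips. In it, $u$ and $v$ have initial runs of different lengths $l<l'$, where possibly $l=0$. The common word after the last flip is a prefix of $\Theta_Y=00001\cdots$, so $g=l'+2\le N$. Moreover $l=0$, since otherwise $\Theta_Y$ would separate the tails at the end of the shorter run.

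The cells between two flipped cells copy the first cells of $\Theta_Y$. These equal $10^{2N-1}$ until one begins with $11$. Comparing cell by cell, we obtain:
\begin{enumerate}
\item[($**$)] a tail of $u$ or $v$ which begins with a flipped cell, or with the cell after one, is $\ge W^*$.
\end{enumerate}
The marker of a flipped cell ends a prefix of $\Theta_Y$. Let $T$ be the tail of $\Theta_Y$ which begins with this marker. It lies between the corresponding tails of $u$ and $v$. By ($**$), (L3) and (L4), the marker is late in $\Theta_Y$.

Suppose that $g<N$. If $T$ begins with a run, this run is longer than $l'$, and $T$ exceeds both tails. If not, then the gap of $T$ is at most $g$. So both gaps equal $N-1$, and the next marker of $T$ is early. By (L3) and ($**$), $T$ is then smaller than both tails. Hence $g=N$.

Thus $u$ is eventually a concatenation of prefixes of $\Theta_Y$ made of whole blocks, each followed by one block with a late marker. No early marker has $z=1$, so this concatenation satisfies (\ref{eq:block}).
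\end{proof}

\subsection{Classes which enter every level}
\begin{Lemma}\label{lem:frame}
Let $E$ be a ray class. Suppose that for every $k$ the angles of some iterate of $E$ lie in $\psi_k(\Sigma)$, and that $E$ is not eventually of period $12q_k$. Then $E$ is a tree with at most $20$ edges.
\end{Lemma}
\begin{proof}
A {\em frame} is a finite tree whose vertices have the types $P$ and $Q$ alternately, and whose edges are disjoint closed intervals in $(0,1)$. It {\em carries} a ray class if every angle of the class lies in an edge, every edge contains such an angle, and angles related by $\sim_X$ lie in edges with the same $X$-vertex.

Suppose that a frame carries $F(E)$. Call an $X$-vertex {\em exceptional} if one of its edges contains $\theta_X$. At any other $X$-vertex, the critical diameter of $X$ divides the preimages of its edges into two groups. At an exceptional vertex we keep them in one group. This defines a double covering of the tree, branched at the exceptional vertices. If there are none, $E$ is carried by a frame with no more edges. If there is one, the covering is a tree, and $E$ is carried by a frame with at most twice as many edges.

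Consider step $k$, and let $n^*$ be the first time at which the angles of $F^{n^*}(E)$ lie in $\psi_{k-1}(\cL_0)$. Divide $\cL_0$ into five sets $C_{00}$, $C_{01}$, $C_{10}$, $C_{11}^0$, $C_{11}^1$ according to $(x_1,z_1)$ and, when this is $(1,1)$, according to $y_1$. For such a set $C$, let $J(C)$ be the convex hull of $\psi_{k-1}(C)$. A $Y$-pair preserves $x_1$. An $X$-pair can join two different sets only if they are $C_{00}$ and $C_{10}$. So, by (S), those $J(C)$ which meet $F^{n^*}(E)$ are the edges of a frame carrying it.

{\bf Claim.} An iterate of $\theta_P$ or $\theta_Q$ which lies in $J(C)$ belongs to $\psi_{k-1}(C)$.

The elements of $C$ have a common prefix ending in $001$, whose last bit is a marker. Under $\iota_{k-1}$ this produces a common prefix which ends with a block having a late marker and a run. It again contains such a word $001$, so the same holds at all lower steps. The iterate in question shares the resulting prefix. The words $\wa$ and $\wb$ determine its position with respect to the holes. By (L4), a run determines its position with respect to the blocks at each lower step. So it is the image under $\psi_{k-1}$ of a shift $u^*$ of a reference sequence of level $k-1$, with $u^*$ in the convex hull of $C$. By (L4), $C$ is not $C_{11}^1$, whose first run is too long, nor $C_{11}^0$, which has runs in two consecutive blocks. In the other three cases, (L3) and (L4) show that the first marker of $u^*$ is early or late exactly as for $C$. The claim follows.

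Now pull the frame back along the orbit of $E$. Suppose that at a time $n\le n^*$ an edge contains $\theta_P$ or $\theta_Q$, and let $t$ be an angle of $F^n(E)$ in this edge. The two angles have the same first $n^*-n$ digits. By the claim, their tails come from the same set $C$. The words which may precede a lift depend only on its $x_1z_1$, so (L2) shows that $t\in\psi_k(\Sigma)$. By the minimality of $n^*$, this happens at most once for $\theta_P$ and once for $\theta_Q$. It cannot happen for both at the same time, by Lemma \ref{lem:tau}.

So $E$ is carried by a frame with at most $20$ edges, whose lengths tend to zero as $k\to\infty$. Hence $E$ has at most $20$ angles. For large $k$ these lie in different edges, and $E$ is a subgraph of the frame.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:top}]
Otherwise some class $E$ contains a walk without backtracking of more than $20$ edges. It suffices to verify the hypotheses of Lemma \ref{lem:frame}. If an iterate of $E$ contains $\theta_P$ or $\theta_Q$, they follow from (S). If not, every iterate of $E$ contains angles $t_0\sim_Xt_1\sim_Yt_2\sim_Xt_3$, for both choices of $X$, and related angles differ in infinitely many digits. The hypotheses then follow by induction on $k$, from Lemma \ref{lem:both} for $k=0$ and from Lemma \ref{lem:xyx} for $k\ge1$, together with (S).
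\end{proof}

\section{A polynomial-like restriction}\label{sec:pl}
Let $\mathcal C(T)$ be the space of generalized polynomials $g(i,z)=(i+1,z^2+c_i)$ on $\Z/2\times\C$ whose filled Julia set $K(g)$ is fiberwise connected (see \cite{IK,SW}). For these maps $|c_i|\le2$ and $|z|\le2$ on $K(g)$, and $\mathcal C(T)$ is compact. Results on polynomials apply to $g^2$ on each fiber.

In this section we assume that the topological mating is conjugate to a rational map $f$. Let $\pi:S^2\to\CC$ be the resulting semiconjugacy from $F$ to $f$, whose fibers are the ray classes. Let $\gamma(t)$ be the image of the ray $t$.

\begin{Theorem}\label{thm:pl}
There is a map $g\in\mathcal C(T)$, all of whose cycles are repelling, with cycles $\alpha_k$, $k\ge1$, such that:
\begin{enumerate}
\item $\alpha_k$ has period $q_{k-1}$, and exactly $N_k$ rays land at each of its points, with rotation number $\pm1/N_k$;
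\item a periodic point at which two rays land belongs to one of $\alpha_1,\dots,\alpha_k$, or has period at least $q_k$;
\item the distance from $\alpha_k$ to the critical points tends to zero.
\end{enumerate}
\end{Theorem}

\subsection{Straightening}
The argument for the next lemma is modelled on \cite{BOPT}.

\begin{Lemma}\label{lem:pl}
All cycles of $f$ are repelling. Near $\gamma(A_0)\cup\gamma(A_{12})$, the map $f^{12}$ restricts to a generalized polynomial-like map with this filled Julia set, of degree two on each component.
\end{Lemma}
\begin{proof}
Since $\gamma$ is onto and the doubling map is topologically exact, $J(f)=\CC$. The fiber over a periodic point consists of finitely many periodic angles, near which doubling is expanding. So no other orbit stays near the cycle. This excludes attracting and indifferent cycles (see \cite{Pe}).

By Lemmas \ref{lem:linked} and \ref{lem:tau}, the sets $K_j=\gamma(A_j)$ are disjoint continua. The critical values lie in $K_0$ and $K_{12}$, whose full preimages are $K_{23}$ and $K_{11}$. The connected set $\gamma((\R/\Z)\setminus I)$ avoids $K_0$ and contains the other $K_j$. So there is a Jordan disk $V\supset K_0$ disjoint from the other $K_j$. Its pullbacks along the cycle are disks, each meeting only one $K_j$. We obtain a proper map $f^{24}:U\to V$ of degree $4$, and counting preimages gives $U\cap f^{-24}(K_0)=K_0$. By the maximum principle, a component of $\CC\setminus K_0$ which meets no $K_j$ would lie in the Fatou set. So $K_0$ is full, and likewise $K_{12}$.

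Uniformize the complements of $K_0$ and $K_{12}$. By reflection, $f^{12}$ induces an analytic covering map of two circles. A non-repelling cycle of this map would produce Fatou points of $f$. By Ma\~n\'e's theorem \cite{Ma} the map is therefore expanding, which gives the required restriction.
\end{proof}

By the straightening theorem \cite{DH,IK}, this restriction is conjugate by a quasiconformal map $h$ to some $g\in\mathcal C(T)$. Put $\varphi_k=h\circ\gamma\circ\psi_k$. By Lemma \ref{lem:lift}, $\varphi_k:\Sigma\to K(g)$ is continuous and identifies pairs. The continuum $V_X^k=\varphi_k(\Sigma_Y)$ contains the critical value $\varphi_k(\Theta_X^k)$. Its $q_k$ successive images, which include $V_Y^k$, are the {\em pieces} of level $k$. Those inside $V_P^{k-1}\cup V_Q^{k-1}$ are the images under $\varphi_{k-1}$ of the legs of step $k$.

For $k\ge1$, let $\alpha_k$ be the cycle of $\varphi_k(0^\infty)$. By Lemma \ref{lem:lift}, $\varphi_{k-1}(W)$ is fixed by $g^{q_{k-1}}$ and belongs to $\varphi_{k-1}(\cL_j)$ for all even $j$. So each piece of level $k$ contains a distinguished point of $\alpha_k$, its {\em root}. The points $\varphi_k(0^\infty)$ converge to the critical values, which proves Theorem \ref{thm:pl}(3).

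\subsection{Rotation numbers}
\begin{Lemma}\label{lem:dense}
Let $\mathcal S$ be the union of the legs of step $k+1$. The set $\Lambda=\varphi_k(\Sigma_Y\cap\bigcup_n\sigma^{-n}\mathcal S)$ is connected and dense in $V_X^k$, for either $X$. If $k\ge1$, a piece of level $k$ remains connected when its root is removed.
\end{Lemma}
\begin{proof}
The legs $\cL_j$ and $\cL_{j+2}$ intersect. So the parts of $\mathcal S$ in $\Sigma_P$ and $\Sigma_Q$ are linked, and they contain the reference sequences. By Lemma \ref{lem:linked}, $\Lambda$ is an increasing union of connected sets, and it is clearly dense. The angles over $\alpha_k$ have period $12q_k$, while $\mathcal S$ contains no sequence of period two. So no iterate of $\Lambda$ meets $\alpha_k$, and the last assertion follows.
\end{proof}

\begin{Lemma}\label{lem:rot}
The map $g^{q_{k-1}}$ permutes the external rays landing at a point of $\alpha_k$ with rotation number $\pm1/N_k$.
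\end{Lemma}
\begin{proof}
Consider step $k$ and the point $a=\varphi_{k-1}(W)$. Let $E$ be the corresponding ray class, a finite tree, and let $\Phi=F^{12q_{k-1}}$. The rays $\psi_{k-1}(\sigma^{2i}W)$ meet at a vertex of $E$. Since $\psi_{k-1}$ is increasing, $\Phi$ rotates them by one step. Let $L$ be the union of the rays with angles in $\psi_{k-1}(\cL_0)$. It is a continuum which meets $E$ and is not contained in it. Moreover $\Phi^N(L)\subset L$ and $h\pi(L)\subset K(g)$. One of the $N$ rays above is not in $L$. Let $\eta$ be a short arc of the equator which starts on this ray and avoids $L$.

Take a small closed disk $\mathcal N$ around $E$, such that $\eta$ crosses the annulus $\mathcal N\setminus E$. The lifts of $\eta$ cut the universal cover of this annulus into strips. Let $\mu\in\Z$ be the index of the strip. For a suitable orientation, $\Phi$ has a lift near $E$ whose $N$-th iterate increases $\mu$ by $1$.

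In the linearizing coordinate at $a$, the external rays landing at $a$ likewise cut the universal cover of the punctured plane into strips. Let $\nu$ be the index of the strip divided by the number of rays. The map $\pi$ is a limit of homeomorphisms, by Moore's theorem, so it has degree $\pm1$. We may thus regard $\nu$ as a function on the first cover, with matching orientation. Our lift of $\Phi$ increases $\nu$ by a constant $\rho$, which represents the rotation number up to sign.

The difference $\delta=\mu-\nu$ descends to a locally constant function on $(L\cap\mathcal N)\setminus E$. In a neighborhood $\mathcal N_0$ of $E$ it satisfies $\delta\circ\Phi^N=\delta+1-N\rho$. Outside $\mathcal N_0$ it is bounded by a constant $C$. There are subcontinua of $(L\cap\mathcal N)\setminus E$ which join $\partial\mathcal N$ to points $z$ arbitrarily near $E$. At such points $|\delta(z)|\le C$. The orbit of $z$ under $\Phi^N$ leaves $\mathcal N_0$ after an arbitrarily large number $r$ of steps, and then $r|1-N\rho|\le2C$. Hence $\rho=1/N$.
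\end{proof}

\subsection{Wakes and model angles}
The rays landing at a point of $\alpha_k$ cut its fiber into sectors. By Lemmas \ref{lem:dense} and \ref{lem:rot}, each piece lies in one sector at its root, apart from the root itself. The $N_k$ pieces with a common root lie in different sectors. Let $U_X^k$ be the sector containing $V_X^k$. We call it a {\em wake}. We shall prove by induction:
\begin{enumerate}
\item[(W$_k$)] Distinct pieces of level $k$ meet only at a common root, and $U_X^k$ meets no piece of level $k$ other than $V_X^k$.
\end{enumerate}

Assume (W$_k$). Then the wakes contain no point of $\alpha_k$. Pull $U_Y^k$ back along the cycle of pieces until $V_X^k$ is reached. The first step passes through a critical point. It produces a {\em strip}, bounded by two rays landing at the root and two rays landing at the opposite point. By (W$_k$) the intermediate strips are disjoint from both wakes, so the remaining steps are univalent. The last strip lies in $U_X^k$, shares its two boundary rays, and is mapped onto $U_Y^k$ with degree two.

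So the interval of angles of each wake has two end intervals, each of which is mapped affinely onto the interval of the other wake. The angles whose orbits stay in the closed strips form a Cantor set in each wake. Binary coding maps this set monotonically onto $\R/\Z$, and transforms the passage from one wake to the other into doubling. We call the image the {\em model angle} of level $k$. The boundary rays of a wake have model angle $0$. Apart from them, distinct periodic rays have distinct model angles. For $k=0$, model angles are ordinary external angles.

\begin{Lemma}\label{lem:wake}
For all $k\ge0$, (W$_{k+1}$) holds, and exactly $N=N_{k+1}$ rays land at each point of $\alpha_{k+1}$. If $k\ge1$, one of the rays landing on $\alpha_{k+1}$ has a model angle of level $k$ within $4^{3-N}$ of $0$.
\end{Lemma}
\begin{proof}
Consider step $k+1$. The cycle $\alpha_{k+1}$ has a point in each of $V_P^k$ and $V_Q^k$. The rays landing there cut the two model circles into arcs. In each circle, the rays landing at the other preimage of the next point have the antipodal model angles. They lie in one arc, which is longer than $1/2$. All other arcs are mapped injectively onto arcs, so every cycle of arcs contains a long one.

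Let $S_j$ be the arc of the sector containing $\varphi_k(\cL_j)$. The legs $\cL_4$ and $\cL_{-1}$ are invariant under changing the first bit, so the long arcs are $S_4$ and $S_{-1}$. Thus there is only one cycle of arcs, and there are exactly $N$ rays. For $k=0$ this finishes the proof. Let $k\ge1$.

{\bf Claim.} The model angle $0$ lies in $S_3$.

Write $u\in\cL_4$ as $u=\epsilon z\cdots$, and let $e(u)$ be the word of length two with bits $\epsilon$ and $\bar\epsilon z$. Put $\cZ_n=\{e(u)^nu:u\in\cL_4\}$. We check that $u\mapsto e(u)^nu$ sends pairs to pairs. A $Y$-pair preserves $\epsilon$. At the new $Y$-positions, the tail exceeds $\Theta_Y$ if $\epsilon=1$, and the bit is then $0$. If $\epsilon=0$, the bit is $z$, and the tail exceeds $\Theta_Y$ exactly when $z=1$. An $X$-pair preserves $z$, and $z=0$ if it changes $\epsilon$. At the new $X$-positions, the tail is smaller than $\Theta_X$ exactly when $\epsilon=z=0$. So pairs go to pairs, and $\cZ_n$ is linked.

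For $n\ge1$, $\cZ_n$ has no periodic element. Indeed, otherwise some $e(u)u$ would be periodic, hence in $\cL_2$, where the first and third bits differ. The leg $\cL_4$ contains $t=\sigma^6W$ and $00t$, both beginning with $00$. So $\sigma\cZ_n$ contains $0(00)^{n-1}t$ and $0(00)^nt$. It follows that $\bigcup_{n\ge2}\varphi_k(\sigma\cZ_n)$ is connected and avoids $\alpha_{k+1}$. It contains the point $\varphi_k(000t)$ of $\varphi_k(\cL_3)$, and it accumulates at the root $\varphi_k(0^\infty)$. This proves the claim.

Hence also $0\in S_4$. The sectors of $\cL_0$ and $\cL_5$ do not contain the roots of level $k$. So they lie in the wakes of level $k$, and (W$_{k+1}$) follows.

Reversing the orientation if necessary, suppose that the rotation number is $1/N$. Write $S_4=(a,b)$ with $a<0<b$. Then $S_3=(a/2,b/2)$, and the next arc is $S_5=(b/2,b/2+|S_5|)$. Doubling sends the endpoints of $S_4$ to those of $S_5$, so $3b/2\equiv|S_5|\pmod1$. Since $b<|S_4|=(1+|S_5|)/2$, we get $b=\frac23|S_5|$. Finally, $S_5$ is mapped injectively onto $S_{2N-1}$ in $2N-6$ steps. So $b<4^{3-N}$.
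\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pl}]
Part (3) was proved above. Part (1) follows from Lemmas \ref{lem:rot} and \ref{lem:wake}. For (2), let $z$ be a periodic point at which two rays land. It lies in a piece of level $0$. Suppose that it lies in a piece of level $l$, which we may take to be $V_X^l$, and is not its root. The two rays have distinct model angles. The model angles of the preimages of $\alpha_{l+1}$ in the set $\Lambda$ of Lemma \ref{lem:dense} are dense. So the two rays separate points of $\Lambda$, and $z\in\Lambda$. Being periodic, $z$ lies in a piece of level $l+1$. By induction, $z$ belongs to some $\alpha_l$ with $l\le k$, or it is a point of a piece of level $k$ other than the root. In the latter case its period is a multiple of $q_k$, by (W$_k$).
\end{proof}

\section{Parabolic limits}\label{sec:par}
We now show that consecutive cycles of the cascade are close.

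\begin{Theorem}\label{thm:par}
Given $k\ge1$, $N_1,\dots,N_k$ and $\varepsilon>0$, there is $N^*$ with the following property. If $N_{k+1}\ge N^*$, then whatever the later $N_l$, and for any map $g$ obtained as in \S\ref{sec:pl}, every point of $\alpha_{k+1}$ is within $\varepsilon$ of a point of $\alpha_k$.
\end{Theorem}

We use the following results on polynomials with connected Julia set.
\begin{itemize}
\item (Yoccoz inequality, \cite{Hu}.) At a repelling fixed point with rotation number $p/q$, a logarithm of the multiplier lies in the closed disk of radius $C/q$ in the right half-plane tangent to the imaginary axis at $2\pi ip/q$. Here $C$ depends only on the degree.
\item (\cite{Hu,GM}.) Every repelling or parabolic periodic point is the landing point of a periodic ray. If the point is repelling, this persists under perturbation.
\item (Kiwi \cite{Ki}.) If there is no irrationally indifferent cycle, the impression of a periodic ray is a single point.
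\item (Goldberg--Milnor \cite{GM}.) Two distinct invariant parabolic basins are separated by two fixed rays with a common landing point.
\end{itemize}

\begin{Lemma}\label{lem:shadow}
Let $G_n\to G$ be monic polynomials of degree $D$ with connected Julia sets. Suppose that the fixed ray $t$ of $G$ lands at a repelling point $b$ and has impression $\{b\}$. Let $\chi$ be the inverse branch of multiplication by $D$ which fixes $t$, and let $\chi'$ be an inverse branch of an iterate. Assume that both map a closed interval containing $t$ into itself. Let $s_n$ be the fixed point of $\chi^{M_n}\circ\chi'$, where $M_n\to\infty$. Then the landing point of the ray $s_n$ of $G_n$ tends to $b$.
\end{Lemma}
\begin{proof}
Choose a small disk $\Delta$ about $b$. For large $n$, $G_n$ is injective on $\Delta$ and has a uniformly contracting inverse branch $\xi_n:\Delta\to\Delta$. There are $\ell>0$ and a neighborhood $J$ of $t$ such that the rays of $G$ with angles in $J$ lie, below potential $\ell$, in a compact subset of $\Delta$.

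Fix $M$ such that $\chi^i\chi'$ takes values in $J$ for $i\ge M$. The ray $\chi^M\chi'(t)$ lands at a point $b^*\in\Delta$ with $G^{M'}(b^*)=b$ for some $M'$. Choose a disk $\Delta'$ about $b$ such that the component of $G^{-M'}(\overline{\Delta'})$ containing $b^*$ lies in $\Delta$. Choose $r$ such that $\xi_n^r(\Delta)$ lies well inside $\Delta'$, and put $\ell'=\ell D^{-r}$. For large $n$, consider the following statements about the rays of $G_n$.
\begin{enumerate}
\item[(A)] For $M\le i\le M_n$, the ray $\chi^i\chi'(s_n)$ lies in $\Delta$ below potential $\ell$.
\item[(B)] The ray $s_n$ lies in $\Delta'$ below potential $\ell'$.
\end{enumerate}
Statement (A) holds down to any fixed positive potential, because B\"ottcher coordinates converge. Wherever (A) holds for $i$, the ray with index $i+1$ is the image under $\xi_n$ of the ray with index $i$. This gives (A) for $i+1$, and after $r$ applications (B), at lower potentials. Pulling back by $G_n^{M'}$, statement (B) gives (A) for $i=M$ at lower potentials. By induction both statements hold at all potentials. So the ray $s_n$ lands in the closure of $\xi_n^{M_n-M}(\Delta)$, which tends to $b$.
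\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:par}]
Suppose not. Then there are maps $g_n\to g$ in $\mathcal C(T)$, with the given $N_1,\dots,N_k$ and with $N_{k+1}\to\infty$, such that $\alpha_{k+1}(g_n)$ and $\alpha_k(g_n)$ converge to disjoint cycles of $g$. Passing to a subsequence, we may assume that the wakes and strips of level $k$ are bounded by the same angles for all $n$. Put $G_n=g_n^{q_k}$ and $G=g^{q_k}$.

Consider the wake containing the ray given by Lemma \ref{lem:wake}. Let $b_n\to b$ be its vertex, and let $a_n\to a$ be the point of $\alpha_{k+1}(g_n)$ in it. The model angle of that ray is $\pm j/(4^N-1)$ with $0<j<64$, where $N=N_{k+1}$. So in base four it has a repeating word of $N-3$ digits $0$, or $N-3$ digits $3$, followed by three further digits. Along a subsequence, its true angle $s_n$ therefore has the form in Lemma \ref{lem:shadow}, where $t$ is a boundary angle of the wake. By the Yoccoz inequality, $G'(a)=1$.

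{\bf Step 1.} {\em The map $g$ has no irrationally indifferent cycle.} Such a cycle would be a limit of repelling cycles of $g_n$ of fixed period. By the Yoccoz inequality, the number of rays landing on them would tend to infinity. Since $q_{k+1}\to\infty$, Theorem \ref{thm:pl} shows that these cycles would be $\alpha_{k+1}(g_n)$. This contradicts $G'(a)=1$.

{\bf Step 2.} {\em The point $b$ is parabolic.} Suppose that it is repelling. A periodic ray of $g$ lands at $b$, and it lands at $b_n$ for large $n$. The rays at $b_n$ form a single cycle, so the ray $t$ of $g$ lands at $b$. By Step 1, Kiwi's theorem and Lemma \ref{lem:shadow}, we get $a=b$, a contradiction. So $b$ is indifferent. By the Yoccoz inequality, its multiplier under $g^{q_{k-1}}$ is $e^{\pm2\pi i/N_k}$.

Thus $g$ has two parabolic cycles. Each has one cycle of immediate basins, containing one critical point, and there are no other periodic bounded Fatou components. In particular $g$ is geometrically finite, and these basins are Jordan domains. They are fixed by $G$, and their period is exactly $q_k$. For $b$ this holds because $b$ is a simple fixed point of $g^{q_{k-1}}$, and so has the same period as $b_n$. If the basins at $a$ had a smaller period $q'$, then $a$ would have the same multiplicity as a fixed point of $g^{q'}$ and of $G$, and $a_n$ would be fixed by $g_n^{q'}$. So $G$ has degree two on each basin, and the closure of each contains exactly one fixed point of $G$.

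{\bf Step 3.} {\em The wakes and strips persist for $g$.} The following argument on limits of rays is a special case of \cite{PZ}. Let $\Gamma$ be a Hausdorff limit of the closures of a ray of $g_n$ landing at $b_n$. Then $\Gamma\cap K(g)$ is a continuum, which contains $b$ and the landing point of the corresponding ray of $g$. The segment of the ray from a point $z_n$ to $G_n(z_n)$ has bounded hyperbolic length in the basin of infinity of $G_n$. If such segments accumulate on the Julia set of $g$, their diameters tend to zero, by Koebe's theorem. So every point of $\Gamma\cap K(g)$ is fixed by $G$ or lies in a Fatou component fixed by $G$. Since each basin has only one fixed point in its closure, $\Gamma\cap K(g)$ lies in the union of $b$ and its basins. In particular the ray of $g$ lands at $b$.

So the rays of $\alpha_k$ land for $g$ in the same pattern as for $g_n$, and they define wakes for $g$. The sector preceding a wake has angular width more than $1/2$, so each wake contains the corresponding critical value. The intermediate strips are disjoint from the wakes. Pulling back step by step, we see that $g$ has strips bounded by the same angles as those of $g_n$.

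The limits of the boundaries of the strips of $g_n$ consist of rays, Fatou points and preimages of $b$. They avoid the cycle of $a$. So the orbit of $a$ follows the strips of $g$, and the rays landing on it have model angles. Both cycles of basins follow the strips as well. Hence neither critical orbit leaves the strips. The set $\mathcal K$ of points of $K(g)$ in our closed wake whose orbits stay in the closed strips is therefore connected.

{\bf Step 4.} The set $\mathcal K$ contains a basin at $a$ and a basin at $b$. They are separated by two rays fixed by $G$, landing at a common point $x$. As $\mathcal K$ is connected, $x\in\mathcal K$. If $x=b$, we take the two rays adjacent to the basin at $b$. In either case the rays have distinct model angles, which belong to $\{0,1/3,2/3\}$. So they cut the model circle into arcs of lengths $1/3$ and $2/3$, and so do their images in the other wake.

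In each wake, the critical value lies in the region facing the short arc, since this region is the image of the region between the preceding two rays and their antipodes. The basin containing this critical value lies in the same region. Its parabolic point is the landing point of a ray fixed by $G$, whose model angle lies in the closed short arc. Since the interior of that arc contains none of $0,1/3,2/3$, this parabolic point belongs to the cycle of $x$. The two critical values are attracted to different cycles, so both $a$ and $b$ belong to the cycle of $x$. This is a contradiction.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}
Take any $N_1\ge6$. For each $k\ge1$ choose $N_{k+1}\ge\max(6,N^*)$, where $N^*$ is given by Theorem \ref{thm:par} with $\varepsilon=2^{-k-4}$. There are uncountably many such sequences. They give uncountably many angles $\theta_Q$, and hence uncountably many pairs $(P,Q)$, since only one ray lands at the critical value of $Q$.

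By Lemma \ref{lem:poly}, $P$ and $Q$ are non-renormalizable, lie in the $1/5$-limb, and have dendrite Julia sets. Part (1) follows from Theorem \ref{thm:top} and Epstein's criterion.

Suppose that the topological mating is conjugate to a rational map, and let $g$ be given by Theorem \ref{thm:pl}. The cycle $\alpha_1=\{(0,z_0),(1,z_1)\}$ is repelling, so $4|z_0z_1|>1$. As $|z_i|\le2$, both of its points are at distance more than $1/8$ from the critical point of their fiber. By Theorem \ref{thm:par}, every cycle $\alpha_k$ is at distance at least
$$\frac18-\sum_{k\ge1}2^{-k-4}=\frac1{16}$$
from the critical points. This contradicts Theorem \ref{thm:pl}(3), and proves part (2). \qed

\begin{thebibliography}{99}
\bibitem{AY} M. Aspenberg and M. Yampolsky, {\em Mating non-renormalizable quadratic polynomials}, Comm. Math. Phys. {\bf 287} (2009), 1--40.
\bibitem{BOPT} A. Blokh, L. Oversteegen, R. Ptacek and V. Timorin, {\em Quadratic-like dynamics of cubic polynomials}, Comm. Math. Phys. {\bf 341} (2016), 733--749.
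\bibitem{Bu} X. Buff, A. Epstein, S. Koch, D. Meyer, K. Pilgrim, M. Rees and Tan Lei, {\em Questions about polynomial matings}, Ann. Fac. Sci. Toulouse Math. {\bf 21} (2012), 1149--1176.
\bibitem{Do} A. Douady, {\em Syst\`emes dynamiques holomorphes}, Ast\'erisque {\bf 105--106} (1983), 39--63.
\bibitem{DH} A. Douady and J. Hubbard, {\em On the dynamics of polynomial-like mappings}, Ann. Sci. \'Ecole Norm. Sup. {\bf 18} (1985), 287--343.
\bibitem{Du} D. Dudko, {\em Matings with laminations}, arXiv:1112.4780.
\bibitem{FY} Y. Fu and F. Yang, {\em Mating Siegel and parabolic quadratic polynomials}, arXiv:2305.15180.
\bibitem{GM} L. Goldberg and J. Milnor, {\em Fixed points of polynomial maps II. Fixed point portraits}, Ann. Sci. \'Ecole Norm. Sup. {\bf 26} (1993), 51--98.
\bibitem{HT} P. Ha\"{\i}ssinsky and Tan Lei, {\em Convergence of pinching deformations and matings of geometrically finite polynomials}, Fund. Math. {\bf 181} (2004), 143--188.
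\bibitem{Hu} J. Hubbard, {\em Local connectivity of Julia sets and bifurcation loci: three theorems of J.-C. Yoccoz}, in: Topological Methods in Modern Mathematics, Publish or Perish, 1993, 467--511.
\bibitem{IK} H. Inou and J. Kiwi, {\em Combinatorics and topology of straightening maps I: compactness and bijectivity}, Adv. Math. {\bf 231} (2012), 2666--2733.
\bibitem{Ju} W. Jung, {\em Quadratic matings and ray connections}, arXiv:1707.00630.
\bibitem{Ki} J. Kiwi, {\em $\R$eal laminations and the topological dynamics of complex polynomials}, Adv. Math. {\bf 184} (2004), 207--267.
\bibitem{Ma} R. Ma\~n\'e, {\em Hyperbolicity, sinks and measure in one dimensional dynamics}, Comm. Math. Phys. {\bf 100} (1985), 495--524.
\bibitem{Mi1} J. Milnor, {\em Local connectivity of Julia sets: expository lectures}, in: The Mandelbrot Set, Theme and Variations, Cambridge Univ. Press, 2000, 67--116.
\bibitem{Mi2} J. Milnor, {\em Periodic orbits, external rays and the Mandelbrot set: an expository account}, Ast\'erisque {\bf 261} (2000), 277--333.
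\bibitem{Pe} R. P\'erez-Marco, {\em Fixed points and circle maps}, Acta Math. {\bf 179} (1997), 243--294.
\bibitem{PM} C. Petersen and D. Meyer, {\em On the notions of mating}, Ann. Fac. Sci. Toulouse Math. {\bf 21} (2012), 839--876.
\bibitem{PZ} C. Petersen and S. Zakeri, {\em Hausdorff limits of external rays: the topological picture}, arXiv preprint.
\bibitem{Re} M. Rees, {\em A partial description of parameter space of rational maps of degree two, I}, Acta Math. {\bf 168} (1992), 11--87.
\bibitem{Sch} D. Schleicher, {\em On fibers and local connectivity of Mandelbrot and Multibrot sets}, Proc. Sympos. Pure Math. {\bf 72} (2004), Part 1, 477--517.
\bibitem{SW} W. Shen and Y. Wang, {\em Primitive tuning via quasiconformal surgery}, arXiv:2010.05199.
\bibitem{Sh} M. Shishikura, {\em On a theorem of M. Rees for matings of polynomials}, in: The Mandelbrot Set, Theme and Variations, Cambridge Univ. Press, 2000, 289--305.
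\bibitem{ST} M. Shishikura and Tan Lei, {\em A family of cubic rational maps and matings of cubic polynomials}, Experiment. Math. {\bf 9} (2000), 29--53.
\bibitem{Sod} E. V. Sodr\'e, {\em Quadratic Hubbard trees, automata, and ray connections}, arXiv:2611.04190.
\bibitem{So} D. S{\o}rensen, {\em Infinitely renormalizable quadratic polynomials, with non-locally connected Julia set}, J. Geom. Anal. {\bf 10} (2000), 169--206.
\bibitem{Ta} Tan Lei, {\em Matings of quadratic polynomials}, Ergodic Theory Dynam. Systems {\bf 12} (1992), 589--620.
\bibitem{Wa} Y. Wang, {\em Primitive tuning for non-hyperbolic polynomials}, arXiv:2103.00732.
\bibitem{YZ} M. Yampolsky and S. Zakeri, {\em Mating Siegel quadratic polynomials}, J. Amer. Math. Soc. {\bf 14} (2001), 25--78.
\end{thebibliography}
\end{document}
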